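\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Weak noise asymptotics]{Weak Noise Asymptotics of the Conductivity of a Disordered Acoustic Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an unpinned harmonic chain with i.i.d.\ masses of mean $1$ and variance $\sigma^2$, in which every velocity changes sign at rate $\ga$. We prove that its Green--Kubo conductivity is asymptotic to $c_*\sigma^{-1}\ga^{-1/2}$ as $\ga\to0$. The constant $c_*$ is universal and is expressed through a one-dimensional diffusion. The same asymptotics holds in the stationary state of $N$ oscillators between two thermostats, provided that $\ga N\to\infty$. Thus the conductivity diverges when the noise is removed, whereas for the pinned chain it is known to vanish.
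\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is heat conduction in a chain of harmonic oscillators with random masses, perturbed by a weak noise that conserves energy. The noise reverses each velocity at the times of a Poisson process of intensity $\ga$. Disorder and noise compete: the first localizes the normal modes, and the second moves energy between them. We ask how the thermal conductivity $\kappa(\ga)$ behaves as $\ga\to0$.

For equal masses $\kappa(\ga)$ is proportional to $1/\ga$. For random masses, variational bounds were given by Bernardin \cite{B}, for a related noise, and by Dhar, Venkateshan and Lebowitz \cite{DVL}, who also explored the weak noise limit numerically and heuristically. Bernardin and Huveneers \cite{BH} proved that $\kappa(\ga)$ is of order $\ga$ for a \emph{pinned} disordered chain, whose localization lengths are bounded. In the unpinned, or \emph{acoustic}, chain the localization length at a low frequency $\om$ is of order $\om^{-2}$, see \cite{MI}. This causes anomalous conduction in the absence of noise \cite{RG,V,AH}. With noise, to our knowledge, neither the order of $\kappa(\ga)$ nor its divergence as $\ga\to0$ has been proved.

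The expected exponent comes from a heuristic argument which we do not claim as new. During the time $1/\ga$ that it survives, a phonon travels a distance $\min(\om^{-2},\ga^{-1})$. Hence $\kappa(\ga)$ should be comparable to $\ga\int\min(\om^{-2},\ga^{-1})^2d\om\asymp\ga^{-1/2}$. We prove this and identify the constant:
\[
\kappa(\ga)\sim\frac{c_*}{\sigma\sqrt\ga},\qquad\ga\to0 .
\]
Here the masses have mean $1$ and variance $\sigma^2$. They are bounded away from $0$ and $\infty$, and need not have a density. The formula holds both for the Green--Kubo conductivity and for the conductivity of a finite chain between two thermostats, see Theorems \ref{thm1} and \ref{thm2}.

Our starting point is the treatment of a Poisson thermostat at a single site by Komorowski and Olla \cite{KO}. They absorb the mean of the noise into a damped propagator. Orthogonality of the remaining martingale terms then gives a closed expansion for the kinetic energy at the thermostat. Its kernel is the square of the propagator, and a sum rule controls the total mass of this kernel. That mass is less than one in \cite{KO}, because waves escape to infinity. When flips act at every site the sum rule gives mass exactly one, and the kernel defines an electrical network with long bonds. Such networks are familiar from models with self-consistent reservoirs \cite{DP,BLL}, and a renewal equation for the ordered chain with flips was studied in \cite{L}.

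Two difficulties remain. First, the heat is carried by the frequencies $\om\asymp\sqrt\ga$, for which damping and localization act on the same length $1/\ga$. Neither is a perturbation of the other. We write the flux through a bond in terms of reflection coefficients and pass to a diffusion limit. Limits of this type are well known, see \cite{FGPS,KVV}, and their physical counterparts go back to Berezinskii \cite{Be}, see also \cite{PK}. Second, the conductivity of a random network involves a corrector. We show that it is negligible. The reason is that distinct frequencies decorrelate, as they do in layered media \cite{FGPS}, so that the linear profile is almost harmonic for the network.

\section{Preliminaries and statement of the results}

\subsection{Notation}
The masses $(m_x)_{x\in\bbZ}$ are i.i.d., with
\[
0<m_-\le m_x\le m_+<\infty,\qquad \bE m_x=1,\qquad \bE(m_x-1)^2=\sigma^2>0 .
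\]
The normalization of the mean is a choice of the unit of time. We write $\bE$ and $\|\cdot\|_p$ for the expectation and the $L^p$ norm with respect to the masses. The expectation over the dynamics, for fixed masses, is denoted by $\bbE$. We assume that $0<\ga\le1$. Positive constants $c,C$ never depend on $\ga$, on the frequency, on the length of the chain or on the site.

\subsection{The dynamics and the Green--Kubo formula}
Let $v_x$ be the velocity of the oscillator $x$, and $r_x$ the stretch of the bond $(x,x+1)$. They evolve according to
\begin{equation}\label{dyn}
\dot r_x=v_{x+1}-v_x,\qquad m_x\,dv_x=(r_x-r_{x-1})\,dt-2m_xv_x(t-)\,d\mathcal N_x(t),
\end{equation}
where the $\mathcal N_x$ are independent Poisson processes of intensity $\ga$. Put $u_x=\sqrt{m_x}\,v_x$ and $\mathbf w=(u,r)$. The energy is $|\mathbf w|^2/2$. Between the flips $\dot{\mathbf w}=A\mathbf w$, where
\[
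A=\begin{pmatrix}0&-B^*\\B&0\end{pmatrix},\qquad (Bu)_x=\frac{u_{x+1}}{\sqrt{m_{x+1}}}-\frac{u_x}{\sqrt{m_x}} .
\]
We let $H=B^*B=M^{-1/2}(-\Delta)M^{-1/2}$, with $M=\operatorname{diag}(m_x)$.

Consider \eqref{dyn} on the ring $\bbZ/N\bbZ$, with masses $m_1,\dots,m_N$. Start it from equilibrium at temperature $T$, so that all $u_x,r_x$ are independent centered Gaussians of variance $T$. The total energy current is $\mathcal J_N=-\frac12\sum_xr_x(v_x+v_{x+1})$. The Green--Kubo conductivity is
\begin{equation}\label{GK}
\kappa(\ga)=\lim_{z\to0+}\lim_{N\to\infty}\frac1{NT^2}\int_0^\infty e^{-zt}\,\bbE\big[\mathcal J_N(t)\mathcal J_N(0)\big]dt .
\end{equation}
The limits exist almost surely and are deterministic, see Proposition \ref{p:GK}.

\subsection{The chain between two thermostats}
Now take \eqref{dyn} on $\{1,\dots,N\}$, $N\ge2$, with free ends $r_0=r_N=0$. Fix $\la>0$ and temperatures $T_L\ne T_R$. Add the Langevin force $-\la v_1dt+\sqrt{2\la T_L}\,dw_L$ to the equation for $m_1v_1$, and $-\la v_Ndt+\sqrt{2\la T_R}\,dw_R$ to that for $m_Nv_N$. Here $w_L,w_R$ are independent Brownian motions. The initial data have finite second moments. The stationary heat current and the corresponding conductivity are
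\[
J_N(\ga)=\lim_{t\to\infty}\frac{\la}{m_1}\big(T_L-\bbE u_1^2(t)\big),\qquad \kappa_N(\ga)=\frac{(N+1)J_N(\ga)}{T_L-T_R}.
\]
Both depend on the masses.

\subsection{The constant $c_*$}
For $s>0$ consider the diffusion on $(1,\infty)$ with generator
\begin{equation}\label{gen}
\mathcal G_sf(X)=2s^2\big((X^2-1)f'(X)\big)'-2(X^2-1)f'(X).
\end{equation}
Its scale function is infinite at both ends, and its speed measure is proportional to $e^{-X/s^2}dX$. So it is reversible, with a unique invariant law, under which $X-1$ is exponential with mean $s^2$. Let $(X_t)$ be the stationary process and $X'$ an independent copy of $X_0$. Define
\begin{equation}\label{Sigma}
\Sigma(s)=E\left[\frac4{X_0+X'}\int_0^\infty e^{-2\int_0^tX_\tau d\tau}dt\right],\qquad c_*=\frac{\sqrt2}\pi\int_0^\infty\Sigma(s)\,ds .
\end{equation}
Jensen's inequality gives $\Sigma(s)\ge(1+s^2)^{-2}$. Since $X_\tau\ge1$, we also have $\Sigma(s)\le E(1+s^2\Gamma/2)^{-1}$, where $\Gamma$ is the sum of two independent standard exponential variables. Integrating in $s$ we get
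\[
\sqrt2/4\le c_*\le\sqrt\pi/2 .
\]

\subsection{The main results}

\begin{thm}\label{thm1}
The Green--Kubo conductivity satisfies
\[
\lim_{\ga\to0+}\sqrt\ga\,\kappa(\ga)=\frac{c_*}\sigma .
\]
\end{thm}

\begin{thm}\label{thm2}
Fix $\la>0$. If $\ga\to0$ and $\ga N\to\infty$, then
\[
\bE\Big|\sqrt\ga\,\kappa_N(\ga)-\frac{c_*}\sigma\Big|\longrightarrow0 .
\]
If instead $\ga N\to0$, then $\sqrt\ga\,\bE\kappa_N(\ga)\to0$.
\end{thm}

The proofs are completed in Section \ref{s:end}. The limit does not depend on $\la$, and depends on the law of the masses only through $\sigma$. The second assertion of Theorem \ref{thm2} shows that $1/\ga$ is the length at which this regime sets in.

\section{The renewal equation and the associated network}

We treat the open chain and the chain on $\bbZ$ together. The latter is referred to as the case $N=\infty$, and all boundary terms are then omitted. For $\om>0$ let
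\[
\zeta=\om^2+2i\ga\om,\qquad G=\big(-\Delta-\zeta M-i\om\la(\delta_1+\delta_N)\big)^{-1},
\]
where $\Delta$ is the Neumann Laplacian and $\delta_x$ is the projection on the site $x$.

The \emph{nodes} of the network are $0,1,\dots,N+1$, or all integers if $N=\infty$. A node $1\le y\le N$ is attached to the site $\hat y=y$ and has weight $g_y=2\ga m_y$. The nodes $0$ and $N+1$ represent the thermostats. They are attached to the sites $\hat y=1$ and $\hat y=N$, respectively, and have weight $\la$. Define the symmetric conductances
\begin{equation}\label{cond}
c_{yy'}=\frac2\pi\,g_yg_{y'}\int_0^\infty\om^2|G_{\hat y\hat y'}|^2d\om .
\end{equation}

\subsection{The open chain}

\begin{prop}\label{p:open}
The limit defining $J_N(\ga)$ exists, and
\begin{equation}\label{dirN}
\kappa_N(\ga)=\frac1{N+1}\min_{\phi_0=\phi_{N+1}=0}\ \sum_{y<y'}c_{yy'}\big(y'-y+\phi_{y'}-\phi_y\big)^2 .
\end{equation}
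\end{prop}

\begin{proof}
Following \cite{KO}, write $\mathcal N_x(t)=\ga t+\tilde{\mathcal N}_x(t)$, with $\tilde{\mathcal N}_x$ a martingale. Then $d\mathbf w=A_\ga\mathbf w\,dt+d\mathbf M$, where $\mathbf M$ is a martingale and $A_\ga$ is obtained from $A$ by adding the friction $2\ga+\la(\delta_1+\delta_N)/m_x$ on $u_x$.

An eigenvector of $A_\ga$ with a purely imaginary eigenvalue has $u=0$, and then $r=0$. Hence $U(t)=e^{tA_\ga}$ decays exponentially. Let $U_{xy}$ be the entries of its $uu$ block. Eliminating $r$ we find
\[
\int_0^\infty e^{i\om t}U_{xy}(t)\,dt=-i\om\sqrt{m_xm_y}\,G_{xy}.
\]
In particular $U_{xy}=U_{yx}$. Put $K_{xy}=(2g_y/m_{\hat y})\int_0^\infty U_{x\hat y}^2\,dt$. By the Plancherel identity, $c_{yy'}=(g_y/m_{\hat y})K_{\hat yy'}$. Integrating $\frac d{dt}|U(t)e_x|^2$, where $e_x$ is the unit vector of the coordinate $u_x$, we get the sum rule
\begin{equation}\label{sum}
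\sum_{y=0}^{N+1}K_{xy}=1,\qquad 1\le x\le N.
\end{equation}

Let $T_x(t)=\bbE u_x^2(t)$ for $1\le x\le N$, and $T_0\equiv T_L$, $T_{N+1}\equiv T_R$. The Duhamel formula and the It\^o isometry give the renewal equation
\[
T_x(t)=\bbE\big(e_x\cdot U(t)\mathbf w(0)\big)^2+\sum_{y=0}^{N+1}\frac{2g_y}{m_{\hat y}}\int_0^tU_{x\hat y}^2(t-\tau)\,T_y(\tau)\,d\tau .
\]
The entries of $G$ do not vanish, see \eqref{green} below, so $K_{x0}>0$. By \eqref{sum} the matrix $(K_{xy})_{1\le x,y\le N}$ has row sums less than one. Iterating the equation, we see that $T_x(t)$ converges to the solution of $T_x=\sum_yK_{xy}T_y$.

Using \eqref{sum} again, we obtain $\sum_yc_{xy}(T_y-T_x)=0$ for $1\le x\le N$, and $J_N=\sum_yc_{0y}(T_0-T_y)$. Thus $J_N/(T_L-T_R)$ is the effective conductance between the nodes $0$ and $N+1$. Formula \eqref{dirN} is the Dirichlet principle.
\end{proof}

\subsection{The Green--Kubo conductivity}
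For a square integrable function $\phi$ of the masses, let $\phi_y$ be its translate by $y$.

\begin{prop}\label{p:GK}
The limits in \eqref{GK} exist almost surely and, with $N=\infty$ in \eqref{cond},
\begin{equation}\label{dirZ}
\kappa(\ga)=\inf_\phi\,\bE\sum_{y\ge1}c_{0y}\big(y+\phi_y-\phi_0\big)^2 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a variational formula.} Let $\mathcal K$ be the Hilbert space of random matrices on $\bbZ$ that are covariant under translations, with the norm $\|Q\|^2=\bE\sum_y|Q_{0y}|^2$. Transposition is an isometry of $\mathcal K$. Uniformly bounded covariant operators act boundedly on it by left and right multiplication. For $2\times2$ block matrices we add the squared norms of the blocks.

The generator preserves quadratic forms $\frac12\mathbf w\cdot Q\mathbf w$. On their symmetric matrices it acts as the bounded operator $\mathcal A+\ga\mathcal S$, where $\mathcal AQ=QA-AQ$ is antisymmetric. The operator $-\mathcal S$ multiplies the blocks $Q^{ur},Q^{ru}$ by $2$, the off-diagonal part of $Q^{uu}$ by $4$, and the rest by $0$. The matrix of the current is $\mathsf J=\mathsf xA-A\mathsf x$, where $\mathsf x$ multiplies $u_x$ by $x$ and $r_x$ by $x+\frac12$.

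By Wick's formula, on the ring,
\[
\frac1{NT^2}\bbE[\mathcal J_N(t)\mathcal J_N(0)]=\frac1{2N}\operatorname{tr}\big(\mathsf J\,e^{t(\mathcal A+\ga\mathcal S)}\mathsf J\big).
\]
This is bounded uniformly in $t$ and $N$. Each coefficient of its power series in $t$ is the spatial average of a local function of the masses. By the ergodic theorem the inner limit in \eqref{GK} equals $\frac12\langle\mathsf J,(z-\mathcal A-\ga\mathcal S)^{-1}\mathsf J\rangle$.

The operator $\mathcal A$ exchanges block diagonal and block off-diagonal matrices, and $\mathsf J$ is block off-diagonal. Therefore
\[
\langle\mathsf J,(z-\mathcal A-\ga\mathcal S)^{-1}\mathsf J\rangle=\min_Q\Big\{\frac{\|\mathsf J+\mathcal AQ\|^2}{z+2\ga}+\langle Q,(z-\ga\mathcal S)Q\rangle\Big\},
\]
where $Q$ is symmetric and block diagonal. Indeed, the Euler--Lagrange equation is the resolvent equation. After multiplication by $z+2\ga$, the expression in braces is monotone in $z$. So the limit $z\to0$ exists and equals the infimum at $z=0$.

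The squared norm of the off-diagonal part of $Q^{uu}$ is $\min_\phi\|Q^{uu}-\phi\|^2$, where $\phi$ stands for $\operatorname{diag}(\phi_y)$. This is the variational form of the splitting of the noise into friction and reinjection of energy. We obtain
\begin{equation}\label{var}
\kappa(\ga)=\inf_{\phi,Q}\Big\{\frac1{2\ga}\|Y\|^2+2\ga\|Q^{uu}-\phi\|^2\Big\},\qquad Y=\mathsf J^{ur}-Q^{uu}B^*+B^*Q^{rr}.
\end{equation}

\emph{Step 2: elimination of $Q$.} Both $B$ and $B^*$ are injective on $\ell^2(\bbZ)$. Hence $B=O\Omega$, with $\Omega=H^{1/2}$ and $O$ covariant and orthogonal. Define commuting self-adjoint operators on $\mathcal K$ by
\[
\Omega_\pm Q=\Omega Q\pm Q\Omega,\qquad H_\pm Q=HQ\pm QH .
\]
Then $\Omega_+^2+\Omega_-^2=2H_+$, and $H_+$ is injective. Let $Y_s,Y_a$ be the symmetric and antisymmetric parts of $YO$. We have
\[
2\|Y\|^2=\|H_+^{-1/2}(\Omega_+Y_a-\Omega_-Y_s)\|^2+\|H_+^{-1/2}(\Omega_+Y_s+\Omega_-Y_a)\|^2 .
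\]
In the first term,
\[
\Omega_+Y_a-\Omega_-Y_s=YB-B^*Y^*=[H,\mathsf x+Q^{uu}],
\]
which does not depend on $Q^{rr}$. The second term is the squared norm of a symmetric matrix, to which $Q^{rr}$ contributes $H_+^{1/2}(O^*Q^{rr}O)$. These contributions are dense among symmetric matrices, so the infimum of the second term is zero.

Put $C_\phi=[H,\mathsf x+\phi]$ and $Q'=Q^{uu}-\phi$. It remains to minimize
\[
\frac1{4\ga}\|H_+^{-1/2}(C_\phi+H_-Q')\|^2+2\ga\|Q'\|^2 .
\]
The minimizer is the symmetric matrix $Q'=-H_-(H_-^2+8\ga^2H_+)^{-1}C_\phi$. It belongs to $\mathcal K$, because $\|H_+^{-1/2}C_\phi\|<\infty$ by the above. Consequently
\begin{equation}\label{var2}
\kappa(\ga)=\inf_\phi\,2\ga\big\langle C_\phi,(H_-^2+8\ga^2H_+)^{-1}C_\phi\big\rangle .
\end{equation}

\emph{Step 3: identification with the network.} We have $\sqrt{m_xm_y}\,G_{xy}=(H-\zeta)^{-1}_{xy}$ and $[\mathsf x+\phi,(H-\zeta)^{-1}]=(H-\zeta)^{-1}C_\phi(H-\zeta)^{-1}$. So the expectation in \eqref{dirZ} equals
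\[
\frac{4\ga^2}\pi\int_0^\infty\om^2\big\|(H-\zeta)^{-1}C_\phi(H-\zeta)^{-1}\big\|^2d\om .
\]
By the spectral theorem, it suffices to show that for $\mu,\mu'>0$
\begin{equation}\label{scalar}
\frac{4\ga^2}\pi\int_0^\infty\frac{\om^2d\om}{|\mu-\zeta|^2|\mu'-\zeta|^2}=\frac{2\ga}{(\mu-\mu')^2+8\ga^2(\mu+\mu')} .
\end{equation}
Let $\ddot q_\mu+2\ga\dot q_\mu+\mu q_\mu=0$, $q_\mu(0)=0$, $\dot q_\mu(0)=1$. Integrate over $[0,\infty)$ the derivatives of the four products of $q_\mu,\dot q_\mu$ with $q_{\mu'},\dot q_{\mu'}$. Solving the resulting linear system gives
\[
\int_0^\infty\dot q_\mu\dot q_{\mu'}\,dt=\frac{2\ga(\mu+\mu')}{(\mu-\mu')^2+8\ga^2(\mu+\mu')} .
\]
The Fourier transform of $\dot q_\mu$ is $-i\om/(\mu-\zeta)$. The Plancherel identity for $\dot q_\mu-\dot q_{\mu'}$ gives \eqref{scalar} when $\mu\ne\mu'$. The case $\mu=\mu'$ follows by continuity.
\end{proof}

\section{Reflection coefficients and the flux through a bond}

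The linear profile sends through the bond $(x,x+1)$, $0\le x\le N$, the flux
\[
\Phi_x=\sum_{y\le x<y'}c_{yy'}(y'-y).
\]
The choice $\phi=0$ in \eqref{dirN} and \eqref{dirZ} shows that
\begin{equation}\label{upper}
\kappa_N(\ga)\le\frac1{N+1}\sum_{x=0}^N\Phi_x,\qquad\kappa(\ga)\le\bE\Phi_0 .
\end{equation}

\subsection{Transfer matrices}
Given a solution of $-\Delta\psi=\zeta M\psi$, put
\[
\chi_x=\frac{\psi_{x+1}-\psi_x}{i\om},\qquad\tilde\psi_x=\frac{\psi_x+\psi_{x+1}}2,\qquad\Psi_x=(a_x,b_x)=\tfrac12\big(\tilde\psi_x+\chi_x,\ \tilde\psi_x-\chi_x\big).
\]
Then $\Psi_{x-1}=S_x\Psi_x$, where $S_x$ depends only on the mass $m_x$. In the coordinates $(\tilde\psi,\chi)$,
\begin{equation}\label{S}
S_x=\begin{pmatrix}1&-i\om/2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\(2\ga-i\om)m_x&1\end{pmatrix}\begin{pmatrix}1&-i\om/2\\0&1\end{pmatrix},\qquad\det S_x=1 .
\end{equation}
With $F(a,b)=|a|^2-|b|^2$ we have
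\begin{equation}\label{balance}
F(\Psi_x)=\re(\bar\psi_x\chi_x)=\re(\bar\psi_{x+1}\chi_x),\qquad F(\Psi_{x-1})-F(\Psi_x)=g_x|\psi_x|^2 .
\end{equation}

Let $\psi^+$ be a nonzero solution with $\chi_N=\la\psi_N$. Let $\psi^-$ be a nonzero solution with $\chi_0=-\la\psi_1$. If $N=\infty$, take instead the solutions that are square summable at $\pm\infty$. By \eqref{balance},
\[
F_x^+:=F(\Psi_x^+)=\sum_{y>x}g_y|\psi^+_{\hat y}|^2>0,\qquad F_x^-:=-F(\Psi_x^-)=\sum_{y\le x}g_y|\psi^-_{\hat y}|^2>0 .
\]
In particular $\psi^\pm$ have no zeros. Define the reflection coefficients and the penetration depths
\[
R_x^+=\frac{b_x^+}{a_x^+},\quad R_x^-=\frac{a_x^-}{b_x^-},\qquad\Lambda_x^+=\sum_{y=x}^N\frac{F_y^+}{F_x^+},\quad\Lambda_x^-=\sum_{y\le x}\frac{F_y^-}{F_x^-},
\]
and let
\[
X_x^\pm=\frac{|\Psi_x^\pm|^2}{F_x^\pm}=\frac{1+|R_x^\pm|^2}{1-|R_x^\pm|^2}.
\]
The pair $(R_x^+,\Lambda_x^+)$ is a function of the masses to the right of the bond. The pair $(R_x^-,\Lambda_x^-)$ is obtained by the same rule from the masses to the left. Hence they are independent, and every statement about one has a mirror image for the other.

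\subsection{A formula for the flux}
For sites $y\le y'$ and any bond $x$,
\begin{equation}\label{green}
G_{yy'}=\frac{\psi_y^-\psi_{y'}^+}{\mathcal W},\qquad\mathcal W=2i\om\,(a_x^-b_x^+-b_x^-a_x^+).
\end{equation}
Insert this into \eqref{cond} and write $y'-y=(y'-x)+(x+1-y)-1$. The sums over $y$ and $y'$ factorize, and we get a formula of Landauer type:
\begin{equation}\label{landauer}
\Phi_x=\frac1{2\pi}\int_0^\infty\mathcal T_x\,(\Lambda_x^++\Lambda_x^--1)\,d\om,\qquad\mathcal T_x=\frac{(1-|R_x^+|^2)(1-|R_x^-|^2)}{|1-R_x^+R_x^-|^2}\le1 .
\end{equation}
In the same way, for $1\le x\le N$,
\begin{equation}\label{Vplus}
V_x^+:=\sum_{y>x}c_{xy}(y-x)=\frac{\ga m_x}\pi\int_0^\infty\frac{|\psi_x^-|^2}{F_x^-}\,\mathcal T_x\Lambda_x^+\,d\om .
\end{equation}
If $V_x^-=\sum_{y<x}c_{xy}(x-y)$, then $V_x:=V_x^+-V_x^-=\Phi_x-\Phi_{x-1}$. All these identities hold frequency by frequency.

\subsection{Estimates and the scaling limit}
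Put $\om_*=(10/m_-)^{1/2}$ and
\[
Z_{x,n}=\max_{0\le k\le n}\|S_{x+1}\cdots S_{x+k}\| .
\]
The next four lemmas hold for all $N\le\infty$. They are proved in Section \ref{s:lemmas}.

\begin{lemma}\label{l:det}
For $\om\le\om_*$ and $k\ge0$ we have
\[
\sum_{y=x+k}^NF_y^+\le\Lambda_*e^{-k/\Lambda_*}F_x^+,\qquad\Lambda_*=C\big(\ga^{-1}+(\ga\om)^{-1/2}\big).
\]
In particular $\Lambda_x^+\le\Lambda_*$. If also $\om\ge\ga$, then $X_x^+\le CZ_{x,n}^2/\min(1,\ga n)$ for all $n\ge1$.
\end{lemma}

\begin{lemma}\label{l:mom}
If $n\om^2\le K$ and $n\ga\le K$, then $\|Z_{x,n}\|_p\le C_{K,p}$ for every $p<\infty$.
\end{lemma}

\begin{lemma}\label{l:lim}
Fix distinct $\alpha_1,\alpha_2>0$. Let $\ga\to0$ and $\ga(N-x)\to\infty$. Then the pairs $(R_x^+,\ga\Lambda_x^+)$, taken at the frequencies $\om=\alpha_j\sqrt\ga$, $j=1,2$, converge jointly in law to two independent pairs.

The limit pair $(R,L)$ corresponding to $\alpha$ satisfies $|R|<1$, and its law is invariant under rotations of $R$. Moreover,
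\[
\Big(\frac{1+|R|^2}{1-|R|^2},\,L\Big)\overset{\rm law}=\Big(X_0,\ \int_0^\infty e^{-2\int_0^tX_\tau d\tau}dt\Big),
\]
where $(X_t)$ is the stationary diffusion \eqref{gen} with $s=\sigma\alpha/\sqrt8$.
\end{lemma}

\begin{lemma}\label{l:loc}
For sufficiently small $\ga$ and $\sqrt\ga\le\om\le\om_*$,
\[
\bE\Lambda_x^+\le C\om^{-2}\big(1+\log(\om^2/\ga)\big).
\]
\end{lemma}

\section{Asymptotics of the flux}

Fix $\delta\in(0,1/2]$. Let $c^\delta,\Phi^\delta,V^\delta$ be obtained by restricting all frequency integrals to the band $\delta\sqrt\ga\le\om\le\sqrt\ga/\delta$. Put
\[
c_\delta=\frac1{2\pi}\int_\delta^{1/\delta}\Sigma\big(\sigma\alpha/\sqrt8\big)\,d\alpha .
\]
By \eqref{Sigma}, $c_\delta\to c_*/\sigma$ as $\delta\to0$.

\subsection{Frequencies outside the band}

\begin{prop}\label{p:tail}
We have
\[
\limsup_{\ga\to0}\ \sup_{N,x}\sqrt\ga\,\bE(\Phi_x-\Phi_x^\delta)\le C\delta\log(1/\delta).
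\]
\end{prop}

\begin{proof}
For $\om\ge\om_*$ the diagonal entries of $G^{-1}$ have modulus at least $\om^2m_--2\ge8$. The Neumann series gives $|G_{yy'}|\le C\om^{-2}2^{-|y-y'|}$. So these frequencies contribute at most $C$ to $\Phi_x$. For the others we use \eqref{landauer} with Lemmas \ref{l:det} and \ref{l:loc}. This bounds $\bE(\Phi_x-\Phi_x^\delta)$ by
\[
C\int_0^{\delta\sqrt\ga}\Big(\frac1\ga+\frac1{\sqrt{\ga\om}}\Big)d\om+C\int_{\sqrt\ga/\delta}^\infty\frac{1+\log(\om^2/\ga)}{\om^2}\,d\om+C .
\]
After multiplication by $\sqrt\ga$, this is at most $C\big(\delta\log(1/\delta)+\ga^{1/4}\big)$.
\end{proof}

\subsection{Frequencies inside the band}
From now on $n=\lceil1/\ga\rceil$ in this section and the next, and constants may depend on $\delta$. By Lemmas \ref{l:det} and \ref{l:mom}, for small $\ga$ and $\om$ in the band,
\begin{equation}\label{band}
\ga\Lambda_x^\pm\le C,\qquad\|X_x^\pm\|_p+\|Z_{x,n}\|_p\le C_p,\quad p<\infty .
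\end{equation}

\begin{prop}\label{p:self}
The norms
\[
\|\sqrt\ga\,\Phi_x^\delta-c_\delta\|_4\qquad\text{and}\qquad\|\ga^{-1/2}V_x^\delta\|_4
\]
are bounded uniformly in $N$, $x$ and small $\ga$. They tend to zero when $\ga\to0$, provided that either $N=\infty$, or $\ga x\to\infty$ and $\ga(N-x)\to\infty$.
\end{prop}

\begin{proof}
Substitute $\om=\alpha\sqrt\ga$ in \eqref{landauer}:
\[
\sqrt\ga\,\Phi_x^\delta=\frac1{2\pi}\int_\delta^{1/\delta}Y_\ga(\alpha)\,d\alpha,\qquad Y_\ga=\mathcal T_x\,\ga(\Lambda_x^++\Lambda_x^--1)\in[0,C].
\]
By Lemma \ref{l:lim} and its mirror image, $Y_\ga(\alpha_1)$ and $Y_\ga(\alpha_2)$ converge jointly in law to independent variables if $\alpha_1\ne\alpha_2$. The average of $\mathcal T$ over the argument of $R^-$ is
\[
\frac{(1-|R^+|^2)(1-|R^-|^2)}{1-|R^+R^-|^2}=\frac2{X^++X^-}.
\]
So the limit of $Y_\ga(\alpha)$ has mean $\Sigma(\sigma\alpha/\sqrt8)$. By dominated convergence, the first two moments of $\sqrt\ga\,\Phi_x^\delta$ tend to $c_\delta$ and $c_\delta^2$. Since this variable is bounded, it converges to $c_\delta$ in $L^4$.

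Next, $\psi_x=\tilde\psi_x-i\om\chi_x/2$, so that
\[
\frac{|\psi_x^-|^2}{F_x^-}=\frac{|1+R_x^-+O(\om)|^2}{1-|R_x^-|^2}\le CX_x^- .
\]
By \eqref{Vplus} and \eqref{band}, $\ga^{-1/2}V_x^{+,\delta}/m_x$ is an integral over $\alpha\in[\delta,1/\delta]$ of variables bounded in every $L^p$. The same argument shows that it converges in $L^4$ to a deterministic constant. By reflection, $\ga^{-1/2}V_x^{-,\delta}/m_x$ converges to the same constant. Subtracting, we obtain the claim for $V_x^\delta$.
\end{proof}

\begin{prop}\label{p:neg}
For small $\ga$ and distinct nodes with $|y-y'|\le n$,
\[
\|g_yg_{y'}/c_{yy'}^\delta\|_2\le C\ga^{-1/2}.
\]
\end{prop}

\begin{proof}
By \eqref{balance}, $F_x^\pm\le\sqrt2\,|\psi_x^\pm||\Psi_x^\pm|$. Hence $|\psi_x^\pm|\ge|\Psi_x^\pm|/(\sqrt2X_x^\pm)$. For sites $x\le x'\le x+n$, formula \eqref{green} gives
\[
\om|G_{xx'}|\ge\frac{|\psi_x^-||\psi_{x'}^+|}{2|\Psi_x^-||\Psi_x^+|}\ge\frac1{4X_x^-X_{x'}^+Z_{x,n}} .
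\]
By \eqref{band}, all negative moments of $\om|G_{xx'}|$ are bounded in the band. Restrict the integral \eqref{cond} to $[\sqrt\ga,2\sqrt\ga]$ and apply Jensen's inequality.
\end{proof}

\section{Completion of the proofs of Theorems \ref{thm1} and \ref{thm2}}\label{s:end}

The upper bounds follow from \eqref{upper}. For the lower bounds we replace $c$ by $c^\delta\le c$ in \eqref{dirN} and \eqref{dirZ}, and show that the corrector gains nothing at leading order.

Put $\Xi_x=\Phi_x^\delta-c_\delta/\sqrt\ga$, so that $V_x^\delta=\Xi_x-\Xi_{x-1}$. Define
\[
q_l=\frac{2(n-l)}{n(n+1)},\qquad\bar\phi_x=\sum_{l=0}^nq_l\phi_{x+l},\qquad\theta_{x,l}=q_lV_x^\delta+\frac{2\,\Xi_x}{n(n+1)} .
\]
The weights $q_l$ sum to one, and
\[
\bar\phi_{x+1}-\bar\phi_x=\frac2{n(n+1)}\sum_{l=1}^n(\phi_{x+l}-\phi_x).
\]
Consequently
\begin{equation}\label{flow}
V_x^\delta(\bar\phi_x-\phi_x)+\Xi_x(\bar\phi_{x+1}-\bar\phi_x)=\sum_{l=1}^n\theta_{x,l}(\phi_{x+l}-\phi_x).
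\end{equation}

\subsection{Proof of Theorem \ref{thm1}}
Expand the square in \eqref{dirZ}. By stationarity and \eqref{flow}, half of the cross term is
\[
\bE\sum_{y\ge1}c_{0y}^\delta\,y\,(\phi_y-\phi_0)=-\bE[V_0^\delta\phi_0]=\bE\sum_{l=1}^n\theta_{0,l}(\phi_l-\phi_0).
\]
Since $2\theta t+ct^2\ge-\theta^2/c$ for $c>0$, we obtain
\[
\bE\Phi_0^\delta-\sum_{l=1}^n\bE\frac{\theta_{0,l}^2}{c_{0l}^\delta}\le\kappa(\ga)\le\bE\Phi_0 .
\]
Proposition \ref{p:neg} gives $\|1/c_{0l}^\delta\|_2\le C\ga^{-5/2}$. Also $|\theta_{0,l}|\le C(\ga|V_0^\delta|+\ga^2|\Xi_0|)$. Therefore
\begin{equation}\label{cost}
\sqrt\ga\sum_{l=1}^n\bE\frac{\theta_{0,l}^2}{c_{0l}^\delta}\le C\Big(\|\ga^{-1/2}V_0^\delta\|_4^2+\|\sqrt\ga\,\Xi_0\|_4^2\Big).
\end{equation}
The right side tends to zero by Proposition \ref{p:self}. By Propositions \ref{p:tail} and \ref{p:self}, all limit points of $\sqrt\ga\,\kappa(\ga)$ lie in $[c_\delta,\,c_\delta+C\delta\log(1/\delta)]$, with $C$ independent of $\delta$. Let $\delta\to0$.\qed

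\subsection{Proof of Theorem \ref{thm2}}
Let $\ga N\to\infty$, so that eventually $N\ge n$. Extend $\phi$ by zero to the right of $N+1$, and set $V_0^\delta:=\Xi_0$ in the definition of $\theta_{0,l}$. Summation by parts and \eqref{flow} give
\[
\sum_{y<y'}c_{yy'}^\delta(y'-y)(\phi_{y'}-\phi_y)=-\sum_{x=1}^NV_x^\delta\phi_x=\sum_{x=0}^N\sum_{l=1}^n\theta_{x,l}(\phi_{x+l}-\phi_x).
\]
Put $\hat c_{x,l}=c_{x,x+l}^\delta$ if $x+l\le N$, and $\hat c_{x,l}=c_{x,N+1}^\delta/n$ otherwise. Then
\[
\sum_{x,l}\hat c_{x,l}(\phi_{x+l}-\phi_x)^2\le\sum_{y<y'}c_{yy'}^\delta(\phi_{y'}-\phi_y)^2 .
\]
As before, it follows that
\begin{equation}\label{sandwich}
\sum_{x=0}^N\Phi_x^\delta-\sum_{x=0}^N\sum_{l=1}^n\frac{\theta_{x,l}^2}{\hat c_{x,l}}\le(N+1)\kappa_N(\ga)\le\sum_{x=0}^N\Phi_x .
\end{equation}

By Proposition \ref{p:neg}, $\|1/\hat c_{x,l}\|_2\le C\ga^{-5/2}$ for $x\ge1$. So the analogue of \eqref{cost} holds at each such $x$. For $x=0$ we have $\|1/\hat c_{0,l}\|_2\le C\ga^{-3/2}$ and $|\theta_{0,l}|\le C\sqrt\ga$. Hence
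\[
\frac{\sqrt\ga}{N+1}\,\bE\sum_{x,l}\frac{\theta_{x,l}^2}{\hat c_{x,l}}\le\frac C{\ga N}+\frac CN\sum_{x=1}^N\Big(\|\ga^{-1/2}V_x^\delta\|_4^2+\|\sqrt\ga\,\Xi_x\|_4^2\Big).
\]
The proportion of $x$ with $\ga\min(x,N-x)\le\sqrt{\ga N}$ tends to zero. By Proposition \ref{p:self} the right side therefore tends to zero, and $\sqrt\ga\,(N+1)^{-1}\sum_x\Phi_x^\delta\to c_\delta$ in $L^1$. Now \eqref{sandwich} and Proposition \ref{p:tail} give
\[
\limsup\bE|\sqrt\ga\,\kappa_N(\ga)-c_\delta|\le C\delta\log(1/\delta).
\]
Letting $\delta\to0$ proves the first assertion.

Suppose next that $\ga N\to0$. In \eqref{landauer} use $\Lambda_x^\pm\le N+1$ for $\om\le N^{-1/2}$, and Lemma \ref{l:loc} for $N^{-1/2}\le\om\le\om_*$. Higher frequencies contribute at most $C$. By \eqref{upper},
\[
0\le\sqrt\ga\,\bE\kappa_N(\ga)\le C\sqrt{\ga N}\,\big(1+|\log(\ga N)|\big)\longrightarrow0.\qquad\qed
\]

\section{Proofs of Lemmas \ref{l:det}--\ref{l:loc}}\label{s:lemmas}

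We drop the superscript $+$ in this section.

\subsection{Proof of Lemma \ref{l:det}}
Since $|\zeta|\le C$, the integer $h=\lceil|\zeta|^{-1/2}\rceil$ is comparable to $|\zeta|^{-1/2}$. For $y+h\le N$ we have
\[
\psi_{y+h}-\psi_y=h(\psi_{y+1}-\psi_y)-\zeta\sum_{l=1}^{h-1}(h-l)m_{y+l}\psi_{y+l}.
\]
Solve this for $\psi_{y+1}-\psi_y$ and take $\ell^2$ norms in $y$. The result is
\begin{equation}\label{equi}
\sum_{y=x+1}^{N-h}|\chi_y|^2\le\frac{C|\zeta|}{\om^2}\sum_{y=x+1}^N|\psi_y|^2,\qquad\text{while}\quad\sum_{y=x+1}^N|\psi_y|^2\le\frac{CF_x}\ga .
\end{equation}
The sequence $F_y$ is nonincreasing, and $F_y\le|\psi_y||\chi_y|$. Using $|\zeta|\ge2\ga\om$, we get
\[
\sum_{y=x}^NF_y\le(h+1)F_x+\frac{C|\zeta|^{1/2}}{\ga\om}F_x\le\Lambda_*F_x .
\]
This holds for every $x$. So the sum on the left decreases at least by the factor $1-1/\Lambda_*$ when $x$ increases by one. The first assertion follows.

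If $\om\ge\ga$, then $|\zeta|\le C\om^2$, $\ga h\le C$ and $\|S_y\|\le1+C\om$. For $N<\infty$ and $N-h<y\le N$, the boundary condition gives $|\Psi_y|^2\le C|\Psi_N|^2\le CF_N\le CF_x$. Together with \eqref{equi}, this yields
\[
\ga\sum_{y=x+1}^N|\Psi_y|^2+|\Psi_N|^2\le CF_x .
\]
We have $|\Psi_y|\ge|\Psi_x|/Z_{x,n}$ for $x\le y\le x+n$. Use the first term on the left if $x+n\le N$, and the second otherwise.\qed

\subsection{Proof of Lemma \ref{l:mom}}
We may take $x=0$. Let $P_k=S_1\cdots S_k$, $\xi_k=m_k-1$ and
\[
\eta=\operatorname{diag}(1,-1),\qquad D=e^{-i\om\eta},\qquad\tilde P_k=P_kD^{-k}.
\]
Suppose that $\om\le C\eps$, $\ga\le C\eps^2$ and $\eps\le1$. For $\ga=0$ and $m_k=1$, the matrix \eqref{S}, written in the coordinates $(a,b)$, is $D+O(\om^3)$. Since $S_k$ is affine in $m_k$, we obtain $\tilde P_k=\tilde P_{k-1}(I+\mathcal Z_k)$, where
\begin{equation}\label{incr}
\mathcal Z_k=\Big(\ga-\frac{i\om\xi_k}2\Big)\begin{pmatrix}1&e^{-2i\om k}\\-e^{2i\om k}&-1\end{pmatrix}+\xi_kO(\eps^2)+O(\eps^3).
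\end{equation}
The $O$ terms here are deterministic. The matrices $\mathcal Z_k$ are independent, with $\|\mathcal Z_k\|\le C\eps$ and $\|\bE\mathcal Z_k\|\le C\eps^2$.

Take $\eps=n^{-1/2}$ and $p\ge2$. The Burkholder--Davis--Gundy inequality gives, for $k\le n$,
\[
\bE\max_{l\le k}\|\tilde P_l\|^p\le C+\frac Cn\sum_{l<k}\bE\|\tilde P_l\|^p .
\]
Gronwall's lemma ends the proof, because $D$ is unitary.\qed

\subsection{The limit of the transfer matrices}\label{s:sde}
Let $\eps\to0$, $\ga/\eps^2\to\beta\in[0,\infty)$ and $\om_j=\alpha_j\eps$, where $\alpha_1\ne\alpha_2$ are positive. Put $\rho_j=\sigma\alpha_j/2$. For every $\vartheta\ne0$ we have $\eps^2\sum_{k\le t/\eps^2}e^{i\vartheta\eps k}\to0$. By \eqref{incr} and the invariance principle for independent variables, the processes $\sum_{k\le t/\eps^2}\mathcal Z_k^j$, $j=1,2$, converge jointly in law to
\[
\mathcal Z^j(t)=\beta t\,\eta-i\rho_j\begin{pmatrix}W_t^0&W_t^j\\-\overline{W_t^j}&-W_t^0\end{pmatrix}.
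\]
Here $W^0$ is a standard real Brownian motion, $W^1,W^2$ are complex Brownian motions with $E|W_t^j|^2=t$, and all three are independent.

We use the following case of \cite[Theorem 5.4]{KP}. Suppose that the driving processes of a linear stochastic equation converge in law. Suppose also that they are sums of martingales with uniformly bounded expected quadratic variations and of processes with uniformly bounded variations, on compact time intervals. Then the solutions converge in law. These assumptions hold by \eqref{incr}. Hence $\tilde P^j_{\lfloor t/\eps^2\rfloor}$, $j=1,2$, converge jointly, locally uniformly in $t$, to the solutions of the It\^o equations $dP^j=P^jd\mathcal Z^j$, $P_0^j=I$.

Set $\hat P_t^j=P_t^je^{i\rho_jW_t^0\eta}$ and $\hat W_t^j=-i\int_0^te^{-2i\rho_jW^0}dW^j$. By L\'evy's theorem, $W^0,\hat W^1,\hat W^2$ are again independent Brownian motions. It\^o's formula gives, in the Stratonovich form and with the index $j$ dropped,
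\begin{equation}\label{sde}
d\hat P=\hat P\circ\big(\beta\eta\,dt+\rho\,d\mathsf W\big),\qquad\mathsf W=\begin{pmatrix}0&\hat W\\\overline{\hat W}&0\end{pmatrix}.
\end{equation}
In particular $\hat P^1$, $\hat P^2$ and $W^0$ are independent, and $\det\hat P=1$. The matrix $\mathsf W$ is Hermitian and anticommutes with $\eta$. Therefore
\begin{equation}\label{mono}
\frac d{dt}F(\hat P_t^{-1}v)=-2\beta|\hat P_t^{-1}v|^2,\qquad\frac d{dt}\big(\hat P_t\eta\hat P_t^*\big)=2\beta\hat P_t\hat P_t^* .
\end{equation}

Fix $t_0$, and let $v$ be independent of the increments of $\hat W$ on $[0,t_0]$, with $F(v)\ge0$. By time reversal of the Stratonovich flow, the vector $(a,b)=\hat P_{t_0-\tau}^{-1}\hat P_{t_0}v$ solves the It\^o system
\[
da=(\beta+\rho^2/2)\,a\,d\tau+\rho\,b\,dW,\qquad db=(-\beta+\rho^2/2)\,b\,d\tau+\rho\,a\,d\overline W,
\]
where $W$ is a complex Brownian motion. For $F=|a|^2-|b|^2$ and $\mathcal I=|a|^2+|b|^2$ this gives
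\begin{equation}\label{FI}
dF=2\beta\mathcal I\,d\tau,\qquad d\mathcal I=(2\beta F+2\rho^2\mathcal I)\,d\tau+d\mathcal M,\qquad d\langle\mathcal M\rangle=2\rho^2(\mathcal I^2-F^2)\,d\tau,
\end{equation}
with $\mathcal M$ a local martingale. Since $F\ge0$, the drift of $\log\mathcal I$ is at least $\rho^2$, and its quadratic variation is bounded. So
\begin{equation}\label{lyap}
E\log|\hat P_1v|\ge\rho^2/2\qquad\text{whenever }|v|=1,\ F(v)\ge0 .
\end{equation}

\subsection{Proof of Lemma \ref{l:lim}}
Take $\eps=\sqrt\ga$, so that $\beta=1$, and shift the bond $x$ to the origin. Consider the sets
\[
\mathbb D_t=\big\{R:\ F\big(\hat P_t^{-1}(1,R)\big)\ge0\big\}.
\]
They decrease in $t$, by \eqref{mono}. The set $\mathbb D_t$ is the image of the closed unit disc under the M\"obius map of $\hat P_t$, so it is a disc of radius $1/(\hat P_t\eta\hat P_t^*)_{11}$. By \eqref{mono} this radius is at most $e^{-2t}$. Hence the discs intersect in a single point $R$.

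Put $F(t)=F(\hat P_t^{-1}(1,R))$. This function is nonnegative and strictly decreasing, hence positive. In particular $|R|<1$. Let $L=\int_0^\infty F(t)/F(0)\,dt$. The pair $(R,L)$ is a function of $\hat P$ alone.

For the chain, normalize $\Psi_0=(1,R_0)$. Diagonal unitary matrices preserve $F$, so $F_k=F(\tilde P_k^{-1}(1,R_0))\ge0$ for every bond $k$ of the chain. This condition passes to the limit. Thus, in any joint limit in law of $(\tilde P,R_0)$, the second component belongs to all $\mathbb D_t$ and equals $R$. It follows that $F_{\lfloor t/\ga\rfloor}/F_0$ converges to $F(t)/F(0)$, locally uniformly. The tail bound of Lemma \ref{l:det} then shows that $\ga\Lambda_0$ converges to $L$.

The argument applies to both frequencies at once. The limits are independent because $\hat P^1$ and $\hat P^2$ are. The law of $\hat P$ is invariant under conjugation by $e^{i\vartheta\eta}$, which rotates $R$ and preserves $L$.

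Finally, let $X_t=|\hat P_t^{-1}(1,R)|^2/F(t)$. By \eqref{mono}, $F(t)/F(0)=\exp(-2\int_0^tX_\tau d\tau)$. The direction of $\hat P_t^{-1}(1,R)$ is given by the intersection of the discs of the shifted flow $\hat P_t^{-1}\hat P_{t+\cdot}$. So $X$ is stationary, and this direction is independent of the increments of $\hat W$ on $[0,t]$. By \eqref{FI}, in reversed time $X=\mathcal I/F$ is a diffusion with drift $2\rho^2X-2(X^2-1)$ and squared diffusion coefficient $2\rho^2(X^2-1)$. It leaves the point $1$ immediately and does not return. Its generator is \eqref{gen} with $2s^2=\rho^2$, that is $s=\sigma\alpha/\sqrt8$. Uniqueness of the invariant law and reversibility complete the proof.\qed

\subsection{Proof of Lemma \ref{l:loc}}
We claim that for small $\ga$ and $\sqrt\ga\le\om\le\om_*$ there is an integer $n$, with $c\le n\om^2\le C$, such that
\begin{equation}\label{growth}
\bE\log|P_nv|\ge c\qquad\text{whenever }|v|=1,\ F(v)\ge0 .
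\end{equation}

For sufficiently small $\om$, say $\om\le\om_1$, take $n=\lfloor\om^{-2}\rfloor$. Suppose that the left side of \eqref{growth} is less than $\sigma^2/16$ along a sequence with $\om\to0$. We may assume that $\ga/\om^2$ and $D^nv$ converge. Apply Section \ref{s:sde} with $\eps=\om$. The variables $\log|P_nv|$ are uniformly integrable by Lemma \ref{l:mom}, since $\det P_n=1$ implies $|\log|P_nv||\le\log\|P_n\|$. By \eqref{lyap}, applied conditionally on $W^0$, the limit of their expectations is at least $\sigma^2/8$. This is a contradiction.

For $\om\in[\om_1,\om_*]$ we use Furstenberg's theorem in the following form, see \cite{BL}. Let $V_k$ be i.i.d., real, bounded and non-constant, and let $\Pi_n$ be the product of $n$ matrices $\left(\begin{smallmatrix}V_k&-1\\1&0\end{smallmatrix}\right)$. Then $n^{-1}\bE\log|\Pi_nv|$ converges to a positive constant, uniformly over unit vectors $v\in\mathbb R^2$. The statement extends to complex $v$ by taking real and imaginary parts.

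At $\ga=0$ the matrices $S_k$ are conjugate to these, with $V_k=2-\om^2m_k$, by a nonrandom change of basis. So for each $\om$ some $n$ makes the left side of \eqref{growth} at least $2$. By continuity it is at least $1$ in a neighbourhood of $(\om,\ga=0)$. Finitely many neighbourhoods cover $[\om_1,\om_*]$, which proves \eqref{growth}.

Now use the inequality $e^{-t}\le1-t+\frac12t^2e^{|t|}$, together with \eqref{growth} and Lemma \ref{l:mom}. We find $\nu\in(0,1)$ and $c>0$ such that $\bE|P_nv|^{-2\nu}\le e^{-c}$ for all $v$ as in \eqref{growth}. The direction of $\Psi_y$ depends only on the masses to the right of the bond $y$, and $F(\Psi_y)>0$. Conditioning on successive blocks of length $n$ gives
\[
\bE\big(|\Psi_{x+kn}|/|\Psi_x|\big)^{2\nu}\le e^{-ck},\qquad x+kn\le N .
\]
We also have
\[
\frac{F_{x+kn}}{F_x}\le\min\Big(1,\ X_x\frac{|\Psi_{x+kn}|^2}{|\Psi_x|^2}\Big),
\]
and $\bE X_x\le C\om^2/\ga$ by Lemmas \ref{l:det} and \ref{l:mom}. Since $\min(1,t)\le t^{\nu/2}$, the Cauchy--Schwarz inequality yields
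\[
\bE\frac{F_{x+kn}}{F_x}\le\min\Big(1,\ C(\om^2/\ga)^{\nu/2}e^{-ck/2}\Big).
\]
By the monotonicity of $F_y$, we have $\Lambda_x\le n\sum_kF_{x+kn}/F_x$, where the sum is over $k\ge0$ with $x+kn\le N$. Summing the last estimate over $k$ proves the lemma.\qed

\end{document}
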